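\documentclass[12pt]{amsart}

\usepackage{amsthm, amsmath, amssymb}

\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cd}{\overline{\D}}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Carleson and von Neumann on the polydisc]{Carleson's theorem and the von Neumann inequality on the polydisc}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}
\maketitle

\section{Introduction}

This note shows that Carleson's interpolation theorem fails on the
bidisc, which answers a question of Agler and McCarthy. It also shows
that both Carleson's theorem and the von Neumann inequality hold on the
polydisc $\D^d$ up to a power of $\log n$, where $n$ is the number of
interpolation nodes or the size of the matrices. For Carleson's theorem
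we find the exact power.

\begin{definition}
A set $\Lambda \subset \D^d$ is \emph{strongly separated} with constant
$\delta>0$ if for each $\lambda\in\Lambda$ there is a holomorphic
$f_\lambda:\D^d\to\cd$ which vanishes on $\Lambda\setminus\{\lambda\}$
and has $|f_\lambda(\lambda)|\geq \delta$. It is \emph{interpolating} if
every bounded function on $\Lambda$ extends to a function in
$H^\infty(\D^d)$.
\end{definition}

Interpolating sets are strongly separated by the open mapping theorem,
and Carleson \cite{Carleson} proved the converse for $d=1$. In more
variables, Berndtsson, Chang and Lin \cite{BCL} studied a sufficient
condition and a necessary condition for interpolation, and showed that
neither is a characterization. Agler and McCarthy \cite{AM01}
characterized the interpolating sequences of the bidisc by positivity
conditions on infinite matrices. They left open whether strong
separation is enough \cite{AM01, AM10}. It is not.

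\begin{theorem} \label{example}
For every $\delta\in(0,1)$ there is a sequence in $\D^2$ which is
strongly separated with constant $\delta$ and is not interpolating. It
is not even a finite union of interpolating sequences.
\end{theorem}

To measure the failure, let $\Lambda$ be finite. Let $M(\Lambda)$ be the
least $M$ such that every function $\Lambda\to\cd$ has a holomorphic
extension bounded by $M$. Let $P(\Lambda)$ be the least norm of a
\emph{linear} extension operator, that is,
\[
P(\Lambda)=\inf\ \sup_{z\in\D^d}\sum_{\lambda\in\Lambda}|g_\lambda(z)|.
\]
The infimum is over holomorphic $g_\lambda$ equal to $1$ at $\lambda$
and to $0$ on the rest of $\Lambda$. We recall in Section 2 that
\begin{equation} \label{MP}
M(\Lambda)\leq P(\Lambda)\leq M(\Lambda)^2.
\end{equation}

\begin{theorem} \label{sharp}
Fix $d\geq 2$ and $\delta\in(0,1)$. There are constants $c,C>0$ such
that for all $n\geq 2$
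\[
c(\log n)^{d-1}\leq \sup_\Lambda P(\Lambda)\leq C(\log n)^{d-1}.
\]
The supremum is over the sets $\Lambda\subset\D^d$ with at most $n$
points which are strongly separated with constant $\delta$.
\end{theorem}

The construction behind the upper bound also applies to commuting
contractive $n\times n$ matrices $T=(T_1,\dots,T_d)$. The von Neumann
inequality $\|p(T)\|\leq\sup_{\T^d}|p|$ holds for $d\leq2$ by And\^o's
theorem \cite{ando} and fails for $d\geq 3$ \cite{varo}. Knese
\cite{Knese} deduced from Kosi\'nski's solution of the three-point Pick
problem \cite{LK} that it holds for $n=3$, and Holbrook \cite{Holbrook}
showed that it fails for $n=4$. How badly can it fail for larger $n$?

Hartz, Richter and Shalit \cite{HRS} obtained constants depending only
on $n$ for row contractions, and Kiri \cite{Kiri} gave such inequalities
on more general operator balls. Hartz \cite{Hartz} obtained a constant
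of order $(\log N)^{d-2}$ for polynomials of degree $N$. We get the same
order of growth in the size of the matrices, with no restriction on the
degree. Throughout,
\[
L_n=e(\log n+6).
\]

\begin{theorem} \label{vn}
Let $d\geq 2$ and let $T$ be a $d$-tuple of commuting contractive
$n\times n$ matrices. For every polynomial $p$, with scalar or matrix
coefficients,
\[
\|p(T)\|\leq L_n^{d-2}\sup_{z\in\T^d}\|p(z)\|.
\]
\end{theorem}

Theorem \ref{vn} is only an upper bound, and we do not claim that its
exponent is optimal. Also, Theorem \ref{sharp} and \eqref{MP} place the
growth exponent of $M(\Lambda)$ between $(d-1)/2$ and $d-1$, but do not
determine it.

Several ideas come from earlier work. Changing density by an outer
function in order to lose only $\log n$ follows Bourgain's work on
polynomially bounded matrices \cite{Bourgain}. Removing one operator at
a time until And\^o's theorem applies is the strategy of \cite{Hartz}.
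The functions in Theorem \ref{partition} are modeled on Jones's
interpolation formula \cite{Jones}. Our examples are families of
rectangles with equal area and different shapes. Such families go back
to Carleson \cite{Carleson2}, and Chalmoukis, Dayan and Hartz \cite{CDH}
used them to distinguish two notions of interpolation for $H^2(\D^2)$.

Section 2 reduces the upper bounds to three statements about the disc,
which are proved in Section 3. Section 4 contains the examples. Section
5 gives consequences for dilations and for the $n$-point Pick problem.

\section{Reductions}

Let $\sigma$ denote normalized Lebesgue measure on a torus, and let
$\rho(a,b)=|a-b|/|1-\bar ab|$, which is a metric on $\D$. The components
of $\lambda\in\D^d$ are written $\lambda^1,\dots,\lambda^d$.

The first inequality in \eqref{MP} is clear. The second is a standard
averaging argument, due to Drury and Varopoulos. For each choice of
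signs $\omega\in\{\pm1\}^\Lambda$, take an extension $F_\omega$ of
$\omega$ bounded by $M(\Lambda)$. Let $h_\lambda$ be the average of
$\omega_\lambda F_\omega$ over all $\omega$. Then $h_\lambda$ is $1$ at
$\lambda$ and $0$ on the rest of $\Lambda$. Bessel's inequality gives
$\sum|h_\lambda|^2\leq M(\Lambda)^2$, so we may take
$g_\lambda=h_\lambda^2$.

Theorem \ref{vn} rests on the following replacement for the Cauchy
kernel.

\begin{theorem} \label{kernel}
Let $B$ be a nonconstant Blaschke product of degree at most $n$. There
is a continuous function $A$ on $\T\times\D$, with each $A(\zeta,\cdot)$
in the disc algebra, such that:
\begin{enumerate}
\item[(a)] $\int_\T|A(\zeta,z)|^2\,d\sigma(\zeta)\leq L_n$ for all $z\in\T$;
\item[(b)] for every polynomial $h$, the function
$h(z)-\int_\T h(\zeta)A(\zeta,z)^2\,d\sigma(\zeta)$ is $B(z)$ times a
holomorphic function on $\D$.
\end{enumerate}
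\end{theorem}

Let $X$ be a strict contraction on a Hilbert space, $U$ its unitary
dilation, and $\nu$ the spectral measure of $U$ at a vector $x$. Both
$\|A(\zeta,X)x\|^2$ and $\|A(\zeta,X)^*x\|^2$ are at most
$\int|A(\zeta,z)|^2\,d\nu(z)$. By (a),
\begin{equation} \label{square}
\int_\T\|A(\zeta,X)x\|^2\,d\sigma\leq L_n\|x\|^2,\qquad
\int_\T\|A(\zeta,X)^*x\|^2\,d\sigma\leq L_n\|x\|^2.
\end{equation}

Now let $B_3,\dots,B_d$ be nonconstant Blaschke products of degree at
most $n$, with kernels $A_3,\dots,A_d$. For a polynomial $p$ define
\begin{equation} \label{tilde}
\tilde p(z)=\int_{\T^{d-2}}p(z_1,z_2,\zeta_3,\dots,\zeta_d)
\prod_{j=3}^dA_j(\zeta_j,z_j)^2\,d\sigma(\zeta).
\end{equation}
Applying (b) to each monomial shows that
\begin{equation} \label{ideal}
\tilde p(z)-p(z)=\sum_{j=3}^dB_j(z_j)q_j(z)
\end{equation}
with $q_j$ holomorphic on $\D^d$.

Let $T$ be any $d$-tuple of commuting strict contractions, and put
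$a(\zeta)=\prod_{j=3}^d A_j(\zeta_j,T_j)$. If $p$ has matrix
coefficients, tensor $a(\zeta)$ with the identity. Since the operators
commute,
\[
\langle\tilde p(T)x,y\rangle=\int_{\T^{d-2}}
\langle p(T_1,T_2,\zeta)a(\zeta)x,\ a(\zeta)^*y\rangle\,d\sigma(\zeta).
\]
And\^o's dilation theorem gives
$\|p(T_1,T_2,\zeta)\|\leq\sup_{\T^d}\|p\|$. Apply the Cauchy-Schwarz
inequality, and then \eqref{square} in one variable at a time. The
result is
\begin{equation} \label{aglerbound}
\|\tilde p(T)\|\leq L_n^{d-2}\sup_{\T^d}\|p\|.
\end{equation}

For Theorem \ref{vn} we may assume by continuity that the matrices are
strict contractions. Choose $B_j$ to have the same zeros as the
characteristic polynomial of $T_j$, with multiplicity. Then
$B_j(T_j)=0$, so $\tilde p(T)=p(T)$ by \eqref{ideal}. Thus Theorem
\ref{vn} follows from Theorem \ref{kernel}.

The upper bound in Theorem \ref{sharp} needs two more facts. Call
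$E\subset\D$ \emph{$\epsilon$-separated} if $\rho(a,b)\geq\epsilon$ for
distinct $a,b\in E$.

\begin{theorem} \label{partition}
Let $n\geq2$ and let $E\subset\D$ be an $\epsilon$-separated set with at
most $n$ points. There are holomorphic functions $\phi_a$, $a\in E$,
such that on $\D$
\[
\phi_a(a)=1,\qquad|\phi_a|\leq11,\qquad
\sum_{a\in E}|\phi_a|\leq C(\epsilon)\log n.
\]
\end{theorem}

\begin{lemma} \label{approx}
Let $0<\delta\leq1/2$ and $w_1,\dots,w_N\in\D$. Suppose there are
holomorphic $h_j:\D\to\cd$ with $|h_j(w_j)|\geq\delta$ and
$|h_j(w_k)|\leq\delta^4$ for $k\neq j$. Then
$\prod_{k\neq j}\rho(w_j,w_k)\geq\delta^4$ for every $j$.
\end{lemma}

We also use the theorems of Carleson and P.~Beurling in the following
form \cite[Chapter VII]{Garnett}. If a finite set $W\subset\D$ satisfies
$\prod_{w'\neq w}\rho(w,w')\geq\eta$ for every $w\in W$, then
$P(W)\leq C(\eta)$.

Let $\Lambda\subset\D^d$ have at most $n$ points and be strongly
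separated with constant $\delta$, with functions $f_\lambda$. We may
assume $\delta\leq1/2$. Put $\epsilon=\delta^4/4\leq1/64$. For $i<d$,
let $E_i$ be a maximal $\epsilon$-separated subset of
$\{\lambda^i:\lambda\in\Lambda\}$, and let $\phi^i_a$ be the functions
of Theorem \ref{partition} for $E_i$.

Assign to each $\lambda$ a point $v\in E_1\times\dots\times E_{d-1}$
with $\rho(\lambda^i,v^i)<\epsilon$ for all $i<d$. Let $G_v$ be the
set of nodes assigned to $v$. For $\lambda\in G_v$ the Schwarz lemma
gives $|\phi^i_{v^i}(\lambda^i)-1|\leq22\epsilon<1/2$.

Fix $v$. For $\lambda\in G_v$ put
$h_\lambda(w)=f_\lambda(\lambda^1,\dots,\lambda^{d-1},w)$, so that
$|h_\lambda(\lambda^d)|\geq\delta$. If $\mu$ is another point of $G_v$,
then $f_\lambda(\mu)=0$ and $\rho(\lambda^i,\mu^i)<2\epsilon$ for $i<d$.
The Schwarz lemma on the polydisc therefore gives
$|h_\lambda(\mu^d)|\leq2\epsilon\leq\delta^4$. By Lemma \ref{approx} and
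the Carleson-Beurling theorem, there are holomorphic functions
$\psi_\lambda$ on $\D$ with
\[
\psi_\lambda(\lambda^d)=1,\qquad\sum_{\lambda\in G_v}|\psi_\lambda|\leq C(\delta).
\]
For $\lambda\in G_v$ set
\[
g_\lambda(z)=\frac{f_\lambda(z)}{f_\lambda(\lambda)}\,\psi_\lambda(z_d)
\prod_{i=1}^{d-1}\frac{\phi^i_{v^i}(z_i)}{\phi^i_{v^i}(\lambda^i)}.
\]
This function is $1$ at $\lambda$ and $0$ on the rest of $\Lambda$.
Summing first over $G_v$ and then over $v$ gives
\[
\sum_{\lambda\in\Lambda}|g_\lambda(z)|\leq
\frac{2^{d-1}C(\delta)}{\delta}\prod_{i=1}^{d-1}\sum_{a\in E_i}|\phi^i_a(z_i)|
\leq C(\log n)^{d-1}.
\]
This is the upper bound in Theorem \ref{sharp}.

\section{A weight on the circle}

Theorems \ref{kernel} and \ref{partition} use the same weight. Let $B$
be a nonconstant Blaschke product of degree at most $n$. For $a\in\D$
and $z\in\T$ write
\[
t_a=1-|a|^2,\qquad P_a(z)=\frac{t_a}{|z-a|^2},\qquad
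\beta(z)=|B'(z)|=\sum_aP_a(z),
\]
where the sum is over the zeros of $B$ with multiplicity. The function
$\beta$ is positive and real analytic on $\T$, and
$\int\beta\,d\sigma\leq n$. Put $q=3+\log n$, so that
$(4n)^{1/q}\leq e$. Choose $u$ holomorphic in a neighborhood of $\cd$
with
\[
|e^{u}|=\beta^{1/q}\quad\text{on }\T.
\]

\begin{proof}[Proof of Theorem \ref{kernel}]
Let
\[
k(\zeta,z)=\frac{1-\overline{B(\zeta)}B(z)}{1-\bar\zeta z}
\]
be the reproducing kernel of the finite dimensional space
$H^2\ominus BH^2$. For $\zeta\in\T$ and $z\in\D$, its numerator and
denominator have positive real part. Taking their principal square roots
defines a continuous $A$ with
\[
A(\zeta,z)^2=k(\zeta,z)e^{u(\zeta)-u(z)}.
\]
For fixed $\zeta$, the right side is holomorphic near $\cd$ and has no
zeros in $\D$. Hence $A(\zeta,\cdot)$ lies in the disc algebra.

Cauchy's formula, applied to $he^u$, gives
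\[
\int_\T h(\zeta)A(\zeta,z)^2\,d\sigma(\zeta)=h(z)-B(z)e^{-u(z)}
\int_\T\frac{h(\zeta)e^{u(\zeta)}\overline{B(\zeta)}}{1-\bar\zeta z}\,d\sigma(\zeta).
\]
This proves (b).

For (a), fix $z\in\T$ and put $b=\beta(z)$. We have
$|k(\zeta,z)|\leq2/|\zeta-z|$. We also have
$\int|k(\zeta,z)|^2\,d\sigma(\zeta)=b$, since $b$ is the limit of
$(1-|B(w)|^2)/(1-|w|^2)$ as $w\to z$. These two facts give
\[
\sigma\{\zeta:|k(\zeta,z)|>t\}\leq\min(1/t,\ b/t^2)\qquad(t>0).
\]
Let $r=q/(q-1)$, so that $1<r<2$. Then
\begin{align*}
\int_\T|k(\zeta,z)|^r\,d\sigma(\zeta)
&\leq r\int_0^bt^{r-2}\,dt+rb\int_b^\infty t^{r-3}\,dt\\
&=\Big(q+\frac q{q-2}\Big)b^{r-1}\leq(q+3)b^{r-1}.
\end{align*}
Thus $\|k(\cdot,z)\|_r\leq(q+3)b^{1/q}$. By H\"older's inequality,
\[
\int_\T|A(\zeta,z)|^2\,d\sigma
=b^{-1/q}\int_\T|k(\zeta,z)|\beta(\zeta)^{1/q}\,d\sigma
\leq(q+3)n^{1/q}\leq L_n. \qedhere
\]
\end{proof}

The order $\log n$ in Theorem \ref{kernel} cannot be improved. If
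$B=z^n$, then $\int A(\zeta,\zeta z)^2\,d\sigma(\zeta)$ is an $H^1$
function of $z$ whose first $n$ Taylor coefficients equal $1$. By
Hardy's inequality its norm is at least $\pi^{-1}\log n$.

\begin{proof}[Proof of Theorem \ref{partition}]
Let $B$ have simple zeros at the points of $E$, and define
\[
\phi_a(z)=\left(\frac{1-|a|^2}{1-\bar az}\right)^2e^{u(a)-u(z)}.
\]
Then $\phi_a(a)=1$. By the maximum principle it suffices to prove the
two estimates at a point $z\in\T$. Since $P_a\leq4/t_a$, Jensen's
inequality gives
\[
|e^{u(a)}|^q=\exp\int P_a\log\beta\,d\sigma
\leq\int P_a\beta\,d\sigma\leq\frac{4n}{t_a}.
\]
With $b=\beta(z)$ it follows that
\begin{equation} \label{phi}
|\phi_a(z)|\leq e\,t_aP_a(z)\,(t_ab)^{-1/q}.
\end{equation}
Because $P_a(z)\leq b$ and $t_aP_a(z)\leq4$, this is at most $4e<11$.

If $t_ab\leq1$, the right side of \eqref{phi} is at most $eP_a(z)/b$.
These points therefore contribute at most $e$ to $\sum|\phi_a(z)|$.

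Each remaining point satisfies $2^{-l-1}<t_a\leq2^{-l}$ for some integer
$l\geq0$ with $2^l<b$. Fix $l$ and cut $\D$ into $2^l$ equal sectors. By
separation, each sector contains at most $C(\epsilon)$ of the points
belonging to $l$. Those in the $j$-th sector from $z$, counted the
shorter way round, have $t_aP_a(z)\leq C/(1+j^2)$. So the sum of
$t_aP_a(z)$ over the points belonging to $l$ is bounded in terms of
$\epsilon$. By \eqref{phi}, the remaining points contribute at most a
constant depending on $\epsilon$ times
\[
\sum_{l\geq0,\ 2^l<b}\left(\frac{2^{l+1}}b\right)^{1/q}
\leq\frac{2^{1/q}}{1-2^{-1/q}}\leq Cq. \qedhere
\]
\end{proof}

It remains to prove the lemma from Section 2.

\begin{proof}[Proof of Lemma \ref{approx}]
Put $\eta=\delta^4$ and $\ell=\log(1/\delta)\geq\log2$. The Schwarz
lemma gives $\rho(w_j,w_k)\geq\delta-\eta\geq3\eta$ for $j\neq k$. Hence
the closed discs $U_k=\{w:\rho(w,w_k)\leq\eta\}$ are disjoint. Let
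\[
u_j(w)=-\sum_{k\neq j}\log\rho(w,w_k),\qquad K=\max_ju_j(w_j),
\]
and fix $j$ attaining the maximum.

Let $k\neq j$. The function $u_k$ is nonnegative and harmonic where
$\rho(w,w_k)<3\eta$, so $u_k\leq2K$ on $\partial U_k$ by Harnack's
inequality. On $\partial U_k$ we therefore have
\[
u_j\leq u_k+\log(1/\eta)\leq2K+4\ell.
\]
The Schwarz lemma also gives $|h_j|\leq2\eta\leq e^{-3\ell}$ there.
Consequently
\[
\log|h_j|+\frac{3\ell}{2K+4\ell}\,u_j
\]
is at most $0$ on each $\partial U_k$ with $k\neq j$. It is subharmonic
off these discs and has upper limit at most $0$ at $\T$. So it is at
most $0$ at $w_j$. This says $3\ell K\leq\ell(2K+4\ell)$, that is,
$K\leq4\ell$.
\end{proof}

\section{Strongly separated sets in the polydisc}

The obstruction to interpolation is the standard estimate
\[
|g(\lambda)|\prod_{i=1}^d(1-|\lambda^i|^2)\leq\int_{\T^d}|g|\,d\sigma,
\qquad g\in H^\infty(\D^d).
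\]
Apply it to the functions $g_\lambda$ in the definition of $P(\Lambda)$
and sum. For every finite $\Lambda\subset\D^d$ we get
\begin{equation} \label{mass}
\sum_{\lambda\in\Lambda}\prod_{i=1}^d(1-|\lambda^i|^2)
\leq P(\Lambda)\leq M(\Lambda)^2.
\end{equation}
We now build strongly separated sets for which the left side is large.

Fix $0<s\leq1$ and an integer $R\geq5$. For $k\geq0$ let
\[
Z_k=\{z\in\D:z^{R^k}=e^{-s}\}.
\]
These sets lie on different circles, and
\begin{equation} \label{level}
\sum_{a\in Z_k}(1-|a|^2)=R^k(1-e^{-2s/R^k})\geq1-e^{-2s}.
\end{equation}
For $a\in Z_k$, let $B_a$ be the Blaschke product with simple zeros at
the points of $Z_0\cup\dots\cup Z_k$ other than $a$. Lemma
\ref{details}, at the end of this section, shows that
\[
|B_a(a)|\geq\gamma:=\frac s{\sinh s}\Big(1-\frac3{R-1}\Big).
\]
We can make $\gamma$ as close to $1$ as we like by choosing $s$ and $R$.

For $m\geq0$ define
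\[
\Lambda_m=\bigcup_{k_1+\dots+k_d=m}Z_{k_1}\times\dots\times Z_{k_d}.
\]
Given $\lambda\in Z_{k_1}\times\dots\times Z_{k_d}\subset\Lambda_m$, put
\[
f_\lambda(z)=B_{\lambda^1}(z_1)\cdots B_{\lambda^d}(z_d).
\]
Then $|f_\lambda(\lambda)|\geq\gamma^d$. Let
$\mu\in Z_{l_1}\times\dots\times Z_{l_d}$ be another point of
$\Lambda_m$. If the multi-indices $k$ and $l$ differ, then $l_i<k_i$ for
some $i$, because they have the same sum. If they agree, then
$\mu^i\neq\lambda^i$ for some $i$. In either case
$B_{\lambda^i}(\mu^i)=0$. So $\Lambda_m$ is strongly separated with
constant $\gamma^d$, whatever the value of $m$.

On the other hand, \eqref{level} gives
\begin{equation} \label{big}
\sum_{\lambda\in\Lambda_m}\prod_{i=1}^d(1-|\lambda^i|^2)
\geq\binom{m+d-1}{d-1}(1-e^{-2s})^d.
\end{equation}
The set $\Lambda_m$ has $\binom{m+d-1}{d-1}R^m\leq(dR)^m$ points. Choose
$s$ and $R$ with $\gamma^d\geq\delta$, and take
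$m=\lfloor\log n/\log(dR)\rfloor$. The binomial coefficient is at least
$(m+1)^{d-1}/(d-1)!$, so \eqref{mass} and \eqref{big} give the lower
bound in Theorem \ref{sharp}.

To prove Theorem \ref{example}, we place copies of the sets $\Lambda_m$
far apart. Let $d=2$, arrange that $\gamma^2>\delta$, and put
$\theta=1-\delta/\gamma^2$. For $m\geq1$ we choose an automorphism
$\tau_m$ of $\D$. Let $E_m=\tau_m(Z_0\cup\dots\cup Z_m)$, and let $C_m$
be the Blaschke product with simple zeros at $E_m$. We require
\begin{equation} \label{far}
|C_l|\geq1-\theta2^{-l}\quad\text{on }E_m,\text{ whenever }l\neq m.
\end{equation}
This can be achieved inductively. As $|\tau_m(0)|\to1$, we have
$|C_m|\to1$ on each earlier set $E_l$, and each earlier $|C_l|$ tends to
$1$ on $E_m$. Define
\[
\Lambda=\bigcup_{m\geq1}\{(\tau_m(z),w):(z,w)\in\Lambda_m\}.
\]

By \eqref{far}, the union of the sets $E_l$ satisfies the Blaschke
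condition. For $\lambda\in\Lambda_m$, the function
\[
f_\lambda(\tau_m^{-1}(z),w)\prod_{l\neq m}C_l(z),
\]
with the usual normalization of the Blaschke factors, is bounded by $1$.
It vanishes on $\Lambda$ except at the point corresponding to $\lambda$,
where its modulus is at least $\gamma^2(1-\theta)=\delta$. So $\Lambda$
is strongly separated with constant $\delta$.

Suppose $\Lambda$ is a union of $r$ interpolating sequences. The open
mapping theorem gives them finite interpolation constants
$M_1,\dots,M_r$. These constants are invariant under automorphisms, so
each $\Lambda_m$ splits into $r$ pieces with constants at most
$M_1,\dots,M_r$. Now \eqref{mass} and \eqref{big} give
\[
(m+1)(1-e^{-2s})^2\leq M_1^2+\dots+M_r^2
\]
for all $m$, which is impossible. This proves Theorem \ref{example}.

On the tridisc, even adding the Carleson measure condition does not
rescue the theorem. The set $\Lambda'=\{(z,z,w):(z,w)\in\Lambda\}$ is
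strongly separated and not interpolating, because $\Lambda$ has both
properties. Nevertheless
\[
\sum_{\lambda\in\Lambda'}|F(\lambda)|^2\prod_{i=1}^3(1-|\lambda^i|^2)
\leq C\|F\|^2_{H^2(\D^3)}.
\]
To see this, note that $E=\bigcup E_m$ is separated, by \eqref{far} and
Lemma \ref{details}. Over each $a\in E$ the last coordinate runs through
a single set $Z_k$. By Lemma \ref{details} and Carleson's theorem, these
sets satisfy the Carleson embedding for $H^2(\D)$ uniformly in $k$. The
sum is therefore at most a constant times
\[
\sum_{a\in E}(1-|a|^2)^2\|F(a,a,\cdot)\|^2_{H^2(\D)}.
\]
By subharmonicity this is bounded by a constant times the area integral
of $\|F(a,a,\cdot)\|^2_{H^2(\D)}$. That integral is at most a constant
times $\|F\|^2$, since restriction to the diagonal maps $H^2(\D^2)$
boundedly into the Bergman space.

Here is the estimate we postponed.

\begin{lemma} \label{details}
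If $a\in Z_k$, then $|B_a(a)|\geq\gamma$.
\end{lemma}

\begin{proof}
The Blaschke product of $Z_l$ is
\[
b_l(z)=\frac{z^{R^l}-e^{-s}}{1-e^{-s}z^{R^l}}.
\]
The zeros in $Z_k\setminus\{a\}$ contribute to $|B_a(a)|$ the factor
\[
(1-|a|^2)|b_k'(a)|=\frac{R^k\sinh(s/R^k)}{\sinh s}\geq\frac s{\sinh s}.
\]
For $l<k$ put $x=R^{l-k}$, so that $|a^{R^l}|=e^{-sx}$. Then
\[
|b_l(a)|\geq\rho(e^{-sx},e^{-s})=\frac{1-t}{1+t},\qquad
t=\frac{\tanh(sx/2)}{\tanh(s/2)}\leq\frac{3x}2,
\]
where the last bound uses $s\leq1$. Hence $|b_l(a)|\geq1-3R^{l-k}$. The
product of these factors over $l<k$ is at least $1-3/(R-1)$.
\end{proof}

\section{The Schur-Agler class}

Commuting $3\times3$ contractions need not have a commuting unitary
dilation \cite{ChoiDavidson}. However, Theorem \ref{vn} allows matrix
coefficients, so $p\mapsto p(T)$ is a completely bounded homomorphism on
the polydisc algebra. Paulsen's similarity theorem and Arveson's
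dilation theorem \cite{Paulsen} then apply. Every $d$-tuple $T$ of
commuting contractive $n\times n$ matrices admits an invertible $S$ with
\[
\|S\|\,\|S^{-1}\|\leq L_n^{d-2}
\]
such that $(S^{-1}T_1S,\dots,S^{-1}T_dS)$ dilates to commuting
unitaries.

The \emph{Schur-Agler norm} of a holomorphic function $f$ on $\D^d$ is
the supremum of $\|f(T)\|$ over all $d$-tuples of commuting strict
contractions. Fix distinct nodes $\lambda_1,\dots,\lambda_n\in\D^d$ and
values $t_1,\dots,t_n\in\C$. Agler's interpolation theorem \cite{AM}
says that an interpolant of Schur-Agler norm at most $\alpha$ exists if
and only if there are positive semi-definite $n\times n$ matrices
$\Gamma^1,\dots,\Gamma^d$ with
\begin{equation} \label{agler}
\alpha^2-t_j\overline{t_k}=\sum_{i=1}^d
(1-\lambda_j^i\overline{\lambda_k^i})\Gamma^i_{j,k},\qquad j,k=1,\dots,n.
\end{equation}
For three nodes, this condition decides the Pick problem in
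$H^\infty(\D^d)$ exactly \cite{Knese}. For $n$ nodes it does so up to a
logarithmic factor.

\begin{theorem}
Let $d\geq2$. Let $\mu$ be the least supremum norm of a holomorphic $f$
on $\D^d$ with $f(\lambda_j)=t_j$ for $j=1,\dots,n$. Let $\alpha$ be the
least nonnegative number for which \eqref{agler} has a positive
semi-definite solution. Then
\[
\mu\leq\alpha\leq L_n^{d-2}\mu.
\]
\end{theorem}

\begin{proof}
The first inequality holds because the Schur-Agler norm dominates the
supremum norm. For the second, let $f$ be an interpolant of supremum
norm $\mu$. Its Fej\'er means $p_N$ are polynomials bounded by $\mu$
which converge to $f$ on $\D^d$.

For $i\geq3$, let $B_i$ have zeros $\lambda_1^i,\dots,\lambda_n^i$, and
form $\tilde p_N$ as in \eqref{tilde}. By \eqref{ideal}, $\tilde p_N$
agrees with $p_N$ at the nodes. By \eqref{aglerbound}, its Schur-Agler
norm is at most $L_n^{d-2}\mu$. A subsequence converges locally
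uniformly to an interpolant with the same bound, and Agler's theorem
gives \eqref{agler}.
\end{proof}

\end{document}
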